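\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\thk}{th}
\DeclareMathOperator{\osc}{osc}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Isolated singularities of Lagrangian MCF]{Isolated singularities of Lagrangian mean curvature flow in complex Euclidean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider rational, almost calibrated Lagrangian mean curvature flows in $\C^2$ with finite topology and ends of multiplicity one. We prove that the curvature blows up at only finitely many points at the first singular time if the Lagrangian angle oscillates by at most $\pi/5$, or if the entropy is less than three. For any oscillation less than $\pi$, the singular set is totally disconnected and has zero area, and every singular point with a special Lagrangian tangent flow, of any multiplicity, is isolated.
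\end{abstract}

\maketitle

\section{Introduction}

A family of immersions $F_t:L\to\C^2$ moves by mean curvature flow (in short MCF) if $\partial_tF_t=H$. The flow preserves Lagrangian surfaces, and A.~Neves \cite{N} showed that it can become singular however small the oscillation of the Lagrangian angle is. A basic problem, raised by Neves and G.~Tian \cite{NT} and again by I.~Castro and A.~M.~Lerma \cite{CL}, is to show that {\em these singularities are isolated}. As observed in \cite{NT}, one must assume that the surface is {\em almost calibrated}, i.e.\ that the oscillation is less than $\pi$. Otherwise a whole line of singular points can appear.

Almost calibrated flows have no Type I singularities (\cite{ChL}, \cite{Wa}), and their tangent flows are unions of planes \cite{N}. This says little about the size of the singular set, because the planes may have multiplicity or meet along lines, as in the blow-down of the translating solitons of D.~Joyce, Y.-I.~Lee and M.-P.~Tsui \cite{JLT}. The case of two transverse planes of multiplicity one was analysed by J.~Lotay, F.~Schulze and G.~Sz\'ekelyhidi \cite{LSS2}; see also \cite{LS} and \cite{Sz}. R.~Buzano and H.~T.~Nguyen \cite{BN} describe, for any multiplicity, the concentration of curvature on selected slices of a blow-up about a fixed point. These results do not control the singular set near a multiple plane or a line of intersection.

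We solve the problem when the oscillation is at most $\pi/5$, with no hypothesis on the tangent flows. Consider a rational, almost calibrated flow in $\C^2$ with bounded area ratios, finite first Betti number and ends of multiplicity one (see Definition~\ref{def}). We prove that, at the first singular time,
\begin{itemize}
\item {\em the singular set is finite if the Lagrangian angle oscillates by at most $\pi/5$, or if the entropy is less than three} (Corollary~\ref{finite});
\item {\em for any oscillation less than $\pi$, a singular point is isolated if it has density two, or if it has a special Lagrangian tangent flow of any multiplicity} (Corollary~\ref{special}).
\end{itemize}
These are parabolic counterparts of the theorems of S.~Chang \cite{Ch} on area-minimizing surfaces and of T.~Rivi\`ere and Tian \cite{RT} on pseudoholomorphic cycles.

In Section 2 we collect the properties of blow-ups that we need. The use of the caloric function $\beta-2t\theta$ to separate sheets comes from \cite{N}; see also \cite{LSS1}.

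In Section 3 we prove that sheets with contact of infinite order at one point of the final slice coincide near that point (Proposition~\ref{suc}). We adapt Almgren's center manifold (\cite{Al}, \cite{DS}) and a Carleman weight of the kind used in \cite{EF}. Related elliptic results are in \cite{BD} and \cite{HS}. Our main device is to work with the multivalued potential of the flow. Its first derivatives are smooth functions on the flow, so Stokes' theorem replaces any Lipschitz approximation.

In Section 4 we use a frequency function (\cite{Al}, \cite{P}) to show that, along a continuum, the sheets either separate or collapse. Hence the singular set is totally disconnected (Theorem~\ref{disc}). In Section 5 a topological count gives the main result, Theorem~\ref{main}.

We do not settle the problem for every almost calibrated flow, and we do not treat compact ambient spaces. Theorem~\ref{main} leaves one configuration open: accumulation along a line contained in at least three planes of a tangent flow, two of whose angles differ by more than $\pi/5$.

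\section{Preliminaries}

\subsection{Lagrangian mean curvature flow}

Write $z=x+iy$ with $x,y\in\R^2$, and $\Omega=dz_1\wedge dz_2$. Surfaces are oriented and immersed. Areas are counted with multiplicity, and connectedness refers to the domain of the immersion. On a Lagrangian surface $\Omega=e^{i\theta}d\mu$ and $H=J\nabla\theta$.

The singular time will be $t=0$. We put
$$s=-t,\qquad \Box=\partial_t-\Delta,\qquad Q_r(\xi)=B_r(\xi)\times(-r^2,0),$$
$$\rho_\xi=(4\pi s)^{-1}e^{-|z-\xi|^2/4s},\qquad \varphi_\xi=H+(z-\xi)^\perp/2s.$$
Distances in space-time are parabolic. The form $y\cdot dx+\theta\,dt$ is closed on the space-time track of a Lagrangian MCF.

\begin{definition}\label{def}
A {\em local flow} is a smooth Lagrangian MCF whose track $M$ is properly immersed in $U\times(-T,0)$, with $U\subset\C^2$ open, and such that:
\begin{itemize}
\item[(i)] its slices $M_t$ have uniformly bounded area ratios;
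\item[(ii)] $\osc\theta\le\pi-\delta$ for some $\delta>0$;
\item[(iii)] it is {\em rational}: the periods of $y\cdot dx+\theta\,dt$ form a discrete group.
\end{itemize}
It is {\em admissible} if moreover $U=\C^2$, $M=L\times[-T,0)$, $b_1(L)<\infty$ and
\begin{equation}\label{ends}
\limsup_{|\xi|\to\infty}\int_{M_{-T}}\rho_\xi\,d\mu<2 .
\end{equation}
\end{definition}

For a proper flow in $\C^2$ it suffices to check (i)--(iii) on the initial surface (see \cite{N}). Condition (\ref{ends}) holds if the ends are $C^1$-asymptotic to pairwise transverse planes of multiplicity one, as in the examples of \cite{N}.

A point $\xi$ is {\em singular} if the curvature is unbounded over every $Q_r(\xi)$. A {\em part} of $M$ over an open set is a union of connected components of its preimage. Parts over cylinders are again local flows.

By (ii) there is $\theta_0$ such that $\Omega_0={\rm Re}(e^{-i\theta_0}\Omega)\ge c\,d\mu$ on all slices. We shall use three standard facts.

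\smallskip
(A) Let a surface be immersed in $\R^N$ with area form at most the pullback of a constant $2$-form $\omega$. Then its relatively compact intrinsic balls of radius $r$ have area at least $c(|\omega|)r^2$, because Stokes' theorem gives an isoperimetric inequality. This applies to each $M_t$.

(B) Huisken's formula $\frac{d}{dt}\int f\rho_\xi=\int(\Box f-f|\varphi_\xi|^2)\rho_\xi$ and its localizations (\cite{Hu}, \cite{E}) define the upper semicontinuous density $\Theta(\xi)$ at $(\xi,0)$. Points with $\Theta\le1$ are not singular \cite{Wh}.

(C) If $f\ge0$ and $\Box f\le Cf$ over $Q_2$, then $\sup_{Q_1}f\le C\int_{Q_2}f\,d\mu\,dt$ (the mean value inequality \cite{E}).
\smallskip

A {\em potential} of $M$ is a function $u$ with $du=y\cdot dx+\theta\,dt$, a priori valued in $\R$ modulo the periods. The function $\beta=2u-x\cdot y$ satisfies
\begin{equation}\label{beta}
J\nabla\beta=z^\perp,\qquad \Box\beta=2\theta,\qquad\Box\theta=0.
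\end{equation}
A unitary change of coordinates adds a constant $c$ to $\theta$ and adds $2ct$ to $\beta$.

\begin{lemma}\label{intervals}
For small $r$, the values of $\beta$ over $Q_r(0)$ are covered by $C$ intervals of length $Cr^2$. In particular, $u$ can be taken real valued there.
\end{lemma}

\begin{proof}
Rescale to $r=1$, so that $|\nabla\beta|+|\Box\beta|\le C$ over $Q_3$. Fix a point of $M$ over $Q_1$, with values $z_0,t_0,\beta_0$. The function $f=|z-z_0|^2+{\rm dist}(\beta,\beta_0)^2$ satisfies $\Box f\ge-C$ where $f\le1$. By the maximum principle, every slice with $t_0-c\le t\le t_0$ has a point with $f\le1$. By (A), the set where ${\rm dist}(\beta,\beta_0)\le C$ has space-time measure at least $c$ over $Q_3$. The total measure is bounded, which gives the covering. For small $r$ the intervals cannot cover the circle of values, so $\beta$ lifts to $\R$.
\end{proof}

\subsection{Blow-ups}

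Let $M^i$ be parabolic rescalings of $M$ about $(\xi_i,0)$ at scales $r_i\to0$, with $\xi_i$ in a compact subset of $U$. We call them {\em conical} if $\int|\varphi_0|^2d\mu\,dt\to0$ on compact subsets of $\{t<0\}$. By (B) and Dini's theorem, this holds if the $\xi_i$ lie in a compact set on which $\Theta$ is constant.

A {\em subcycle} of an integral current $\mathcal C$ in an open set is an integral current $\mathcal C'$ without boundary there such that $\|\mathcal C'\|+\|\mathcal C-\mathcal C'\|=\|\mathcal C\|$. The next lemma is a variant of \cite[Theorem A]{N} and \cite[Theorem 3.1]{NT}.

\begin{lemma}\label{cone}
Given a conical sequence, there are a subsequence and a finite sum $\mathcal C$ of Lagrangian planes through $0$ such that $M^i_{t_i}\to\mathcal C$ for every bounded sequence $t_i<0$. The convergence holds as currents, as oriented varifolds and locally in Hausdorff distance. Unions of components of $M^i_{t_i}$ in an open set subconverge in the same way to subcycles of $\mathcal C$. For a part of $M^i$ over a cylinder, the subcycle does not depend on the time.
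\end{lemma}

\begin{proof}
A subsequence converges to a self-similar Brakke flow \cite{I}. By (B) with $f=\theta^2$, it satisfies $\int_{-\infty}^0\int|H|^2\rho_0<\infty$. By self-similarity it then has $H=z^\perp=0$. Hence $\int(|H|^2+|z^\perp|^2)d\mu\,dt\to0$ on compact subsets of $\{t<0\}$. By \cite[Proposition 5.1]{N}, Lagrangians with bounded angle and area ratios and with $\int|H|^2\to0$ locally subconverge to finite sums of special Lagrangian currents. So suitable slices converge to a sum of special Lagrangian cones, which in dimension two are sums of planes.

The integral $\int|H|^2d\mu\,dt$ is locally bounded up to $t=0$, so $\int_{Q_R}|H|\,d\mu\,dt\to0$. Thus all slices of $M^i$, or of a part, have the same limit as currents, and local masses increase by at most $o(1)$ in time. There is no cancellation in $\mathcal C$, since $\Omega_0>0$ on its planes. Lower semicontinuity of mass therefore gives convergence of the masses, for the slices and for their complementary unions of components. Reshetnyak's theorem gives convergence of oriented varifolds, and (A) gives Hausdorff convergence.
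\end{proof}

In particular $\Theta$ is an integer. By the constancy theorem, a subcycle of $\mathcal C$ in a ball about $0$ is a cone. We call $\mathcal C$ a {\em book} if it has at least two distinct planes and all its planes contain a common line, the {\em axis}. The distinct planes of a book have distinct angles.

We say that $M$ {\em splits} at $\xi$ if, over some $Q_r(\xi)$, it is the disjoint union of two parts of positive density at $\xi$.

\begin{lemma}\label{nosplit}
Let $\Gamma$ be a compact set on which $\Theta\equiv m\ge1$, and suppose that $M$ splits at no point of $\Gamma$.
\begin{enumerate}
\item For small $r$ and all $\xi\in\Gamma$, only one component of $M$ over $Q_{2r}(\xi)$ meets $Q_r(\xi)$.
\end{enumerate}
Let $M^i\to\mathcal C$ be rescalings about points of $\Gamma$.
\begin{enumerate}
\item[(2)] Every limit point of the rescaled sets $\Gamma$ lies on all planes of $\mathcal C$.
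\item[(3)] If $\mathcal C$ is $m$ times the plane $y=0$, with angle $0$, then $u,y,\theta\to0$ uniformly over each $Q_R$, after adding constants to $u$.
\item[(4)] If $\mathcal C$ is a book with axis $\mathcal A$, then $\theta$ approaches the set of its angles uniformly over bounded sets at positive distance from $\mathcal A\times\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) failed for a sequence $r_i\to0$, two complementary parts would converge to nonzero subcones. By (B) both would have density less than $m$ at $\xi_i$, so $M$ would split there. Part (2) follows from upper semicontinuity of the density.

By (1) and Lemma~\ref{intervals} we can normalize $\beta$ so that $|\beta|\le C(|z|^2+s)$. By (\ref{beta}), $\psi=\beta-2t\theta$ satisfies $\Box\psi=0$ and $|\nabla\psi|=2s|\varphi_0|$. Now $\nabla\psi$, $H$ and $z^\perp$ tend to zero in $L^2_{loc}$. The evolution of $\psi^2d\mu$ then shows that its limit is independent of $t$. The divergence theorem for $\zeta\psi^2z$, with $\zeta$ a test function, shows that this limit is homogeneous of degree two. It is at most $C|z|^4\|\mathcal C\|$, so it vanishes. By (C), $\psi\to0$ uniformly over each $Q_R$.

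By (C) again, $\theta$ converges uniformly near any point lying on only one plane of $\mathcal C$. This proves (3), and (4) away from $\mathcal A$. For $t$ bounded away from $0$, $\theta$ is uniformly close to the intrinsically Lipschitz function $\beta/2t$. It approaches the set of angles in measure on each slice, so (A) completes the proof of (4).
\end{proof}

\section{Unique continuation at the singular time}

\subsection{Comparison with graphs}

For $X\in\R^2\times(-\infty,0]$, let $Q_r(X)$ be the set of points $(x,t)$ with $t<0$ at distance less than $r$ from $X$. When $M$ is close to the plane $y=0$, the projection $\varpi=(x,t)$ is proper over these cylinders, with some degree $m$. We only use unitary coordinates in which $|\theta|\le\pi-\delta/2$.

Fix a small $c_0>0$. For a smooth function $\phi(x,t)$ with $|D^2\phi|\le c_0$, put
$$h=\phi_t-{\rm tr}\arctan D^2\phi,\quad \|h\|=\sup(|h|+|Dh|+|h_t|),\quad a=(I+(D^2\phi)^2)^{-1}.$$
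We call $\phi$ a {\em solution} if $h=0$. Then the graph of $D\phi$ moves by MCF. The equation is a small perturbation of the heat equation, so solutions satisfy interior estimates of all orders. Likewise the $L^1$ norm of the difference of two solutions controls its interior derivatives. Time derivatives count twice in the order.

The Cauchy problem on $\R^2$ with small smooth data and right-hand side is solved by contraction in H\"older spaces. After cutting off $\phi$ and $h$, this gives:

\smallskip
(D) If the derivatives of $\phi$ of orders $2$ to $4$ are small on $Q_2(X)$, there is a solution on $Q_1(X)$ within $C\|h\|$ of $\phi$ in $C^1$.
\smallskip

On $M$ we define
$$v=u-\phi,\qquad p=y-D\phi,\qquad q=\theta-\phi_t,\qquad\tau=|\nabla p|,$$
so that $dv=p\cdot dx+q\,dt$. With $G^{ij}=\langle\nabla x_i,\nabla x_j\rangle$ we have
\begin{equation}\label{box}
\begin{gathered}
\Box v=q-\langle\nabla p_i,\nabla x_i\rangle,\qquad \Box p=-Dh+(G^{ij}-a^{ij})D\phi_{ij},\\
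\Box q=-h_t+(G^{ij}-a^{ij})\phi_{ijt}.
\end{gathered}
\end{equation}

Let $\sigma=dx_1\wedge dx_2\wedge dt$. For a smooth function $f$ on $M$, let $D_if\,\sigma$ and $D_tf\,\sigma$ denote the smooth forms $df\wedge\iota_{\partial_{x_i}}\sigma$ and $df\wedge\iota_{\partial_t}\sigma$. They obey the Leibniz and chain rules, and they integrate to zero if $f$ has compact support. Moreover $D_iv=p_i$, $D_tv=q$, $D_ip_j=D_jp_i$ and $D_tp_i=D_iq$. Thus we may integrate by parts as if $v$ were a function of $(x,t)$, in any expression that is linear in its second derivatives. Finally,
\begin{equation}\label{eq}
\begin{gathered}
|G-a|+|q+h|\le C\tau,\qquad (c-C\tau^2)\,d\mu\,dt\le\sigma\le d\mu\,dt,\\
(q+h-a^{ij}D_ip_j)\,\sigma=O(\tau^2)\,d\mu\,dt .
\end{gathered}
\end{equation}
Indeed, where $\tau$ is small, $M_t$ is locally a graph with $\theta={\rm tr}\arctan D^2u$, and (\ref{eq}) is Taylor's formula. Elsewhere all the terms are bounded.

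We write $\bar f$ for $1/m$ times the signed sum of $f$ over the fibres of $\varpi$.

\begin{lemma}\label{est}
Suppose that the derivatives of $\phi$ of orders $2$ to $4$ are small and that $|v|+|p|\le e$ over $Q_2(X)$, with $e$ small. Then:
\begin{enumerate}
\item $\displaystyle\sup_{Q_1}(v^2+|p|^2+q^2)+\int_{Q_1}\tau^2\le C\int_{Q_2}(v^2+|p|^2)+C\|h\|^2$;
\item if $\phi$ is a solution, there is a solution $\hat\phi$ on $Q_{1/2}$ with $|\hat\phi-\phi|\le Ce$ and $\|\bar u-\hat\phi\|_{L^1}\le Ce^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{box}) and (\ref{eq}),
\begin{equation}\label{cacc}
\Box|p|^2\le-\tau^2+C|p|^2+C\|h\|^2 .
\end{equation}
Integrating against a cutoff bounds $\int\tau^2$, and hence $\int q^2$. Also $f=v^2+|p|^2+q^2+\|h\|^2$ satisfies $\Box f\le Cf$, so (C) gives (1).

If $h=0$, then $(\partial_t-a^{ij}\partial_{ij})\bar v$ is a measure of mass at most $Ce^2$ on $Q_1$, by (\ref{eq}). Subtracting its parabolic potential, we obtain a solution $\psi$ of the homogeneous equation with $\|\bar v-\psi\|_{L^1}\le Ce^2$. The interior derivatives of $\psi$ are $O(e)$, so the error of $\phi+\psi$ is $O(e^2)$. Now apply (D).
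\end{proof}

\begin{definition}
The {\em thickness} $\thk(\xi,r)$ is the infimum of $\sup_{Q_r(\xi)}(|v|+r|p|)$ over all coordinates centred at $\xi$ and all solutions $\phi$ on $Q_r$. We say that $M$ is {\em flat} at $\xi$ if, for some potential, $\thk(\xi,r)=O(r^K)$ for all $K$. We say that $M$ is {\em collapsed} if there are $m\ge1$ and a connected, properly embedded $C^2$ surface $N$ such that $\Theta=m$ on $N$, $\Theta=0$ off $N$, and $M$ is flat at every point of $N$.
\end{definition}

At unit scale, $|v|+|p|$ is comparable to the distance from $(z,\beta)$ to the corresponding lift of the graph of $D\phi$. So a small change of coordinates alters it only by a bounded factor, on a slightly smaller cylinder.

\subsection{Flat points}

\begin{proposition}\label{suc}
If a local flow is flat at $\xi$ and $\Theta(\xi)\ge1$, then it is collapsed over some $Q_r(\xi)$.
\end{proposition}

\begin{proof}
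We choose first a large $\alpha_0$ and then a small $\eps$. The constants below depend on neither.

{\bf Step 1: a center flow.} Take $\xi=0$. Call a pair $(Y,r)$, with $Y\in Q_5$ and $r\le\eps$, {\em thin} if $|v|+r|p|\le r^{20}$ over $Q_r(Y)$ for some solution on $Q_r(Y)$. Otherwise call it {\em thick}. By flatness, the comparison solutions at successive dyadic scales differ by $O(r^K)$ for all $K$, so their jets at the origin converge. After a unitary change of coordinates and a large dilation, we may therefore assume that $|u|+|y|\le\eps^{21}$ over $Q_6$ and that thick pairs satisfy
\begin{equation}\label{thick}
r\le\eps^2(|Y|/5)^{400},\qquad r=O(|Y|^K)\ \text{ for all }K.
\end{equation}
Define the positive, $\frac1{100}$-Lipschitz function
$$\ell(X)=\max\Big\{\eps^2e^{-1/s},\ \sup_{(Y,r)\ {\rm thick}}\big(r-d(X,Y)/100\big)\Big\}.$$
All pairs $(X,r)$ with $\ell(X)<r\le\eps$ are thin. Telescoping from $r=\eps$ shows that their solutions have interior derivatives of order at most $19$ bounded by $C\eps$.

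Apply Lemma~\ref{est}(2) at scales comparable to $\ell(X)$. Neighbouring solutions $\hat\phi$ are within $C\ell^{38}$ of $\bar u$ in mean, so their derivatives of order $j$ differ by at most $C\ell^{38-j}$. Glue them with a Whitney partition of unity for $\ell$. We obtain a smooth $\phi$ on $Q_4$, with derivatives of order at most $19$ bounded by $C\eps$, such that
\begin{equation}\label{center}
|v|+|p|+|q|\le C\ell^{18},\quad |h|+|Dh|+|h_t|\le C\ell^{34},\quad \ell^{-4}\!\int_{Q_\ell(X)}\!\tau^2\le C\ell^{36}.
\end{equation}

{\bf Step 2: a Carleman inequality.} Let $x$ now denote normal coordinates at $0$ for the metric $a(\cdot,0)^{-1}$, and transform $a$ and $\sigma$ accordingly. Then $\|a-I\|_{C^1}\le C\eps$, and $ax-x=O(s)$ by the Gauss lemma. For $\alpha\ge\alpha_0$ and $\frac12\le R\le1$, put
$$\varsigma=\frac{\alpha s}{R^2},\quad g(\varsigma)=\varsigma^{1/4}-1-\log\varsigma,\quad \lambda=\alpha g(\varsigma),\quad W=e^{\lambda-|x|^2/8s},$$
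$$E=\{\varsigma<1,\ W>1\}=\{\varsigma<1,\ |x|^2<8R^2\varsigma g(\varsigma)\}.$$
Let $b^2<4$ be the maximum of $8\varsigma g(\varsigma)$ on $(0,1)$, attained at $\varsigma_*$. Assume:
\begin{itemize}
\item[$(*)_{\alpha,R}$] every thick pair for which $Q_{100r}(Y)$ meets $\{|x|\le bR,\ s\le R^2/\alpha\}$ has $r\le\alpha^{-400}$.
\end{itemize}
On $E$ we have $|X|\le C\varsigma^{1/3}$ and $s\le1/\alpha$. So $(*)$ and (\ref{thick}) give $\ell\le Cs^{100}$ on $E$, and the same bound for the radii of the thick pairs contributing to $\ell$. Also $\log W$ oscillates by $O(s)$ on $Q_{2s^2}(X)$ for $X\in E$. By (\ref{thick}), $W\ell$ vanishes to infinite order on $E$ as $s\to0$. Hence
$$A=\sup_Es^{10}W\ell^{20}$$
is finite, and no boundary terms at $t=0$ occur below.

Consider
$$Z=sD_t-\tfrac12x\cdot D,\qquad \gamma=s^{-2}e^{-|x|^2/4s},\qquad \mathcal L=s\gamma^{-1}D_i(\gamma a^{ij}D_j).$$
The field $Z$ preserves $\gamma\sigma$. By (\ref{eq}) and $ax-x=O(s)$,
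\begin{equation}\label{ZL}
(Zv-\mathcal Lv)\,\sigma=s\,O(|Dv|+|h|+\tau^2)\,d\mu\,dt.
\end{equation}
Let $\chi$ be a cutoff function of $\log W$ on $E$, equal to $0$ for $\log W\le1$ and to $1$ for $\log W\ge2$. Put $w=\chi e^\lambda v$ and $\kappa=\varsigma^{1/4}/64$. Integration by parts gives
\begin{multline}\label{carl}
\int(Zw-\mathcal Lw-wZ\lambda)(Zw+\kappa w)\,\gamma\sigma
=\int\Big[(Zw)^2+s\big(\kappa a-\tfrac12Za\big)(Dw,Dw)\\
+\big(\tfrac12Z^2\lambda-\kappa Z\lambda-\tfrac12Z\kappa\big)w^2\Big]\gamma\sigma .
\end{multline}
Here $0<Z\lambda\le\alpha$, $Z^2\lambda=4\alpha\kappa$, $Z\kappa=-\kappa/4$ and $|Za|\le C\eps(|x|+s)\le\kappa/4$. So the bracket is comparable to
$$\mathcal Q=(Zw)^2+\kappa s|Dw|^2+\alpha\kappa w^2 .$$

Insert (\ref{ZL}) on the left of (\ref{carl}), and use $\sigma\ge(c-C\tau^2)d\mu\,dt$ on the right. The term $s|Dw||Zw+\kappa w|$ is absorbed, since $s/\kappa\le64/\alpha$. Terms with derivatives of $\chi$ are supported where $W\le e^2$, and are bounded by (\ref{center}). For the other terms use $|w|+|Dw|+|Zw|\le Cs^{-2}e^\lambda\ell^{18}$, and integrate $\tau^2$ over Whitney cylinders. This yields
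\begin{equation}\label{Qbound}
\int\mathcal Q\gamma\,d\mu\,dt\le C+C\sup_Es^{-10}W^2\ell^{52}\le C+C\alpha^{-1}A^2 .
\end{equation}

{\bf Step 3: $A\le C$.} Let $X\in E$. If $\log W(X)\le3$, or if $\ell(X)=\eps^2e^{-1/s}$, then $W\ell^{20}\le C$ at $X$. Otherwise $\chi=1$ and $\mathcal Q\gamma\ge cW^2(v^2+|p|^2)$ on $Q_{2s^2}(X)$. Lemma~\ref{est}(1) at scale $s^2$, with (\ref{center}) and (\ref{Qbound}), gives
$$s^{10}W(X)\sup_{Q_{s^2}(X)}(|v|+|p|+|h|+|Dh|+|h_t|)\le C+C\alpha^{-1/2}A.$$
A thick pair $(Y,r)$ contributing to $\ell(X)$ has $Q_{2r}(Y)\subset Q_{s^2}(X)$. By (D) and thickness, $r^{20}$ is at most $C$ times the last supremum. Thus $A\le C+C\alpha^{-1/2}A$, and $A\le C$.

{\bf Step 4: iteration.} Let $\eta=\alpha^{-1/4}$ and $s_*=\varsigma_*R^2/\alpha$. At $s=s_*$ and $|x|\le b(R-\eta)$ we have $W\ge e^{c\eta\alpha}$, and so $|v|+|p|\le e^{-c\eta\alpha}$.

Let $\phi'$ solve the Cauchy problem from $t=-s_*$ with initial value a cutoff of $\phi$. Relative to $\phi'$, the function $f=v^2+|p|^2$ satisfies $f\le1$ and $\Box f\le Cf$. In Euclidean coordinates, the functions
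$$\exp\big(K(\pm(x_i-x_i^0)-c\eta)+K^2(t+s_*)\big),\qquad K=c\eta/2s_*,$$
have $\Box\ge0$, because $G^{ii}\le1$. Use their sum as a barrier on squares of half-side $c\eta$ centred at $x^0$. The maximum principle gives
\begin{equation}\label{small}
f\le e^{-c\sqrt\alpha}\qquad\text{for }|x|\le b(R-2\eta),\ s\le s_*.
\end{equation}
Put $\alpha'=2\alpha/\varsigma_*$ and $R'=R-3\eta$. By $(*)_{\alpha,R}$, each thick pair occurring in $(*)_{\alpha',R'}$ has $Q_r(Y)$ inside the region (\ref{small}). Its radius is therefore at most $e^{-c\sqrt\alpha}\le(\alpha')^{-400}$, which proves $(*)_{\alpha',R'}$.

By (\ref{thick}), $(*)_{\alpha_0,1}$ holds. The numbers $3\eta$ along the iteration have sum less than $1/2$. Hence (\ref{small}) holds on $|x|\le b/2$ for a geometric sequence $\alpha\to\infty$. So there the slices converge, with degree $m=\Theta(0)$, to the graph of $D\phi(\cdot,0)$, and $M$ is flat at each point of this graph.
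\end{proof}

\section{The singular set is totally disconnected}

\subsection{Linear models}

In this subsection $\Gamma$ is as in Lemma~\ref{nosplit}. Consider rescalings $M^i$ about points of $\Gamma$ at scales tending to zero, numbers $\eps_i\to0$, and solutions $\phi_i\to0$ on $Q_{R_i}$ with $R_i\to\infty$. Divide $v,p,q$ by $\eps_i$. Suppose that then $\bar v\to0$ in $L^1_{loc}$ and that $\limsup_i\sup_{Q_R}(|v|+|p|)$ grows at most polynomially in $R$. By Lemma~\ref{est}, the same bound holds for $q$, and $\tau/\eps_i$ is bounded in $L^2_{loc}$.

After passing to a subsequence, the push-forwards of $d\mu\,dt$ by $(x,t,v,p,q)$ converge to a measure $\nu$, which we call a {\em linear model}. The rescaled sets $\Gamma$ converge to a set $\Gamma_\nu\subset\R^2$. We say that $\nu$ is {\em nonzero} if $v$ does not vanish $\nu$-almost everywhere.

By (\ref{eq}), $(q-D_ip_i)\sigma\to0$ in mass. Hence $\nu$ satisfies every first order identity obtained from the heat equation by multiplying by a function of $(x,t,v,p,q)$ and integrating by parts. In particular, for test functions $f(x,t,v)$,
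\begin{equation}\label{weak}
\int(f_{x_i}+p_if_v)\,d\nu=\int(f_t+qf_v)\,d\nu=\int(qf+p_if_{x_i}+|p|^2f_v)\,d\nu=0.
\end{equation}
The functions $\overline{f(v)}$ are bounded in $BV_{loc}$, so they subconverge almost everywhere. Off a set of measure $o(1)$, the fibres of $\varpi$ consist of $m$ positive points. Therefore, over almost every $(x,t)$, the distribution of $v$ under $\nu$ is a sum of $m$ unit atoms.

Write $\nu=\nu_t\,dt$. For $x_0\in\R^2$, let $\rho$ be the backward heat kernel on $\R^2$ centred at $(x_0,0)$, and put
$$I(s)=\int v^2\rho\,d\nu_t,\qquad \mathcal D(s)=2s\int|p|^2\rho\,d\nu_t,\qquad V=(x-x_0)\cdot p+2tq.$$
The multipliers $v\rho$ and $V\rho$ give, as in (\ref{carl}),
$$sI'=\mathcal D=\int vV\rho\,d\nu_t,\qquad s\mathcal D'=\int V^2\rho\,d\nu_t.$$
By Cauchy--Schwarz, $\log I$ is convex in $\log s$. So for a nonzero model $I>0$, and $N_{x_0}=\mathcal D/I$ is nondecreasing. If $N_{x_0}\equiv k$, then $V=kv$ almost everywhere.

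By (\ref{weak}), the sum of the $m$ values of $|v|$ is subcaloric. Comparing it with its heat extension from $t=-4r^2$ and using Cauchy--Schwarz, we get
\begin{equation}\label{supI}
\sup_{Q_r(x_0)}|v|\le C\,I(4r^2)^{1/2}.
\end{equation}
Thus $N_{x_0}(\infty)$ is the growth exponent of $v$ and does not depend on $x_0$. We call it the {\em degree} of $\nu$.

Let $P_k=e^{t\partial_2^2}x_2^k$ be the heat polynomial of degree $k$. Its zeros are simple for $t<0$. A model is a {\em profile} if, after a rotation of $\R^2$, it is the sum of the $1$-jet graphs of $a_1P_k,\dots,a_lP_k$ with positive integer multiplicities $m_j$, where $a_1<\dots<a_l$. These graphs are its {\em leaves}, and the $x_1$-axis $\mathcal A$ is its {\em axis}. Since $\sum m_ja_j=0$, a nonzero profile has $l\ge2$.

\begin{lemma}\label{profile}
If $N_0\equiv N_{x_0}\equiv k$ for some $x_0\ne0$, then $\nu$ is a profile of degree $k$ with axis $\R x_0$.

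If $\nu$ is a profile, then on $M^i$ the pair $(v,p)$ approaches the union of the graphs of $a_j(P_k,DP_k)$, uniformly over each $Q_R$. Where these graphs stay apart, $M^i$ decomposes into $l$ corresponding parts, on which $q$ also converges uniformly.
\end{lemma}

\begin{proof}
Take $x_0$ on the $x_1$-axis. Then $p_1=0$ and $2tq+x_2p_2=kv$ almost everywhere. For a test function $f(x,t,v,p_2)$ we have $\int fD_1p_1\,\sigma=-\int p_1D_1f\,\sigma\to0$ on $M^i$. So $\int D_2f\,\sigma=0$ becomes
$$\int\Big(f_{x_2}+p_2f_v+\frac{kv-x_2p_2}{2t}f_{p_2}\Big)d\nu=0.$$
Thus $\nu$ is invariant under the flow in $x_2$ of Hermite's equation $2tv''+x_2v'=kv$. Nonzero solutions of polynomial growth exist only for integer $k$, and they are multiples of $P_k$. By (\ref{weak}), the distribution of the multiple $v/P_k$ is locally constant off $\{P_k=0\}$. By the invariance it is constant. It is a sum of $m$ unit atoms, so $\nu$ is a profile.

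Now let $\nu$ be a profile. The integrals $\int_{M^i_t}f(x,v)\,dx_1dx_2$ are uniformly Lipschitz in $t$, so $v$ converges in distribution on every sequence of slices. Since $|\nabla v|\le C$, (A) shows that $v$ approaches the leaves uniformly. Away from $\{P_k=0\}$ this separates $M^i$ into $l$ parts. On the $j$-th part, Lemma~\ref{est}(1) with $\phi_i+\eps_ia_jP_k$, whose error is $o(\eps_i)$, gives uniform convergence of $p$ and $q$.

Near $\{P_k=0\}$ we use the following inequality for the normalized $p$:
\begin{equation}\label{qr}
|\nabla p|^2d\mu\le-C\,dp_1\wedge dp_2+C\,d\mu .
\end{equation}
To see it, note that two Lagrangian planes with the same angle are complex lines for one orthogonal complex structure. So the projection of one onto the normal space of the other is conformal, with a fixed orientation. Here the angles of $M^i_t$ and of the graph of $D\phi_i$ differ by $O(\eps_i)$, which gives (\ref{qr}).

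Stokes' theorem now gives $\int\zeta^2|\nabla p|^2\le C\int(|\nabla\zeta|^2+\zeta^2)$ on each slice. With a logarithmic cutoff, $\int|\nabla p|^2\le C/|\log\lambda|$ on balls of radius $\lambda$. By (\ref{qr}), fact (A) applies to the immersion $(z/\lambda,p)$, uniformly in $\lambda\le1$. Given $\varrho>0$, choose $\lambda$ with $1/|\log\lambda|\ll\varrho^2$. Then each intrinsic $\varrho$-ball of this immersion has $\mu$-area at least $c\varrho^2\lambda^2$. For large $i$ it must therefore contain points at a fixed distance from $\{P_k=0\}$. Hence $(v,p)$ is within $C\varrho+o(1)$ of the leaves at its centre. The last assertion follows from Lemma~\ref{est}(1) as before.
\end{proof}

For $k\le1$ the graphs of $a_j(P_k,DP_k)$ stay apart everywhere. So by Lemma~\ref{nosplit}(1), {\em nonzero profiles have degree $k\ge2$}. For these, the graphs meet only over $\mathcal A\times\{0\}$.

\begin{lemma}\label{models}
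\begin{enumerate}
\item Suppose that rescalings about points of $\Gamma$ satisfy $\thk(0,R)\le C\eps_iR^K$ for each $R\ge1$ and large $i$, where $\eps_i\to0$. Then a subsequence has a linear model of degree at most $K$. It is nonzero if $\thk(0,1)\ge\eps_i$.
\item If $\xi\in\Gamma$ is not flat and all tangent cones at $\xi$ are multiple planes, then some rescalings about $\xi$ have a nonzero linear model.
\item If there are nonzero linear models, their degrees have a minimum $k$. A nonzero model of degree $k$ has $N_x\equiv k$ for all $x\in\Gamma_\nu$. The same holds within the class of models with $\Gamma_\nu=\R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cone $\mathcal C$ lies in a smooth surface, so it is a multiple plane, say $y=0$. For each $R$, replace the comparison solutions by those of Lemma~\ref{est}(2). For different $R$ these differ by $O(\eps_i^2)$, and a diagonal sequence gives the model. If it is zero, then $p=0$ by (\ref{weak}), and $\thk(0,1)=o(\eps_i)$ by Lemma~\ref{est}(1).

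(2) By Lemma~\ref{nosplit}(3), $\thk(\xi,r)=o(r^2)$. For some $K$, the ratio $\thk(\xi,r)/r^K$ is unbounded. Fix a small $r_0$, choose $r_i\to0$ at which this ratio is at least half its supremum over $[r_i,r_0]$, and apply (1).

(3) Let $\nu_j$ be nonzero models of bounded degree. Recentre each at a point of $\Gamma_{\nu_j}$, dilate it arbitrarily, and normalize it by $I(1)=1$. By (\ref{supI}), $\sup_{Q_R}|v|\le CR^{N_0(4R^2)}$ for $R\ge1$. By (\ref{weak}) and Lemma~\ref{est}(1), the approximating flows satisfy uniform polynomial bounds for $v$ and $p$. A diagonal sequence then shows that a weak limit of the $\nu_j$ is a linear model. It is nonzero, since $I(s)\ge1$ for $s\ge1$.

Applied to a minimizing sequence, this shows that the minimum $k$ is attained. Applied to blow-ups of one model at $x\in\Gamma_\nu$, it gives a nonzero model of degree at most $N_x(0^+)$. So $N_x(0^+)\ge k$. Both operations preserve the condition $\Gamma_\nu=\R^2$.
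\end{proof}

\subsection{Separation of sheets}

By a {\em continuum} we mean a compact connected set with more than one point.

\begin{proposition}\label{sep}
Let $\Gamma$ be a continuum on which $\Theta\equiv m\ge1$. Then $M$ splits or is flat at some point of $\Gamma$.
\end{proposition}

\begin{proof}
Suppose not. We choose an extremal blow-up and show that it persists at all smaller scales. This will separate the sheets.

{\bf Step 1: the model.} If some rescalings about points of $\Gamma$ converge to a book, choose such a book with the largest number $l$ of distinct planes. Call these planes its leaves, and let $\theta_1<\dots<\theta_l$ be their angles. In this {\em book case} put $k=2$, $\eps_i=1$ and $q=\theta$.

Otherwise Lemma~\ref{models}(2) gives nonzero linear models. Each $\Gamma_\nu$ is unbounded, so by Lemmas~\ref{profile} and \ref{models}(3) every nonzero model of minimal degree $k$ is a profile, with $k\ge2$ and $\Gamma_\nu\subset\mathcal A$. In this {\em linear case} choose one with the largest number $l$ of leaves.

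Let $M^i$ and $\Gamma^i$ be the corresponding rescalings. Subcontinua of $\Gamma^i$ joining $0$ to $\partial B_{1000}$ subconverge to a segment of the axis $\mathcal A$. After recentring, this segment contains $\mathcal A\cap B_{400}$. In the rest of the proof $v,p,q$ are not normalized.

Fix a small $\eta$. For $\xi\in\Gamma^i$, translate $\xi$ to $0$ and dilate by $1/r$. When $k=2$, allow also a unitary change of coordinates. Call $(\xi,r)$ {\em good} if the following then hold.
\begin{itemize}
\item[(a)] $\Gamma^i\cap B_{20}$ is within $\eta$ of $\mathcal A$, and $\Gamma^i\cap\bar B_{10}$ contains a continuum whose projection to $\mathcal A$ covers $\mathcal A\cap B_9$.
\item[(b)] Over the points of $Q_{20}$ at distance more than $\frac1{10}$ from $\mathcal A\times\{0\}$, the flow is a disjoint union of parts $M_1,\dots,M_l$.
\item[(c)] In the book case, the original angle satisfies $|\theta-\theta_j|\le\eta$ on $M_j$.
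\item[(d)] In the linear case, $M_j$ has degree $m_j$. Moreover there is a solution on $Q_{40}$, with $|D^2\phi|\le\eta$, for which $(v,p,q)/(\eps_ir^{k-2})$ is within $\eta$ of the $j$-th leaf on $M_j$, and $(v,p)/(\eps_ir^{k-2})$ is within $\eta$ of the union of the leaves over all of $Q_{20}$.
\end{itemize}
Fix $r_0>0$. By Lemmas~\ref{nosplit} and \ref{profile}, all pairs with $|\xi|\le3$ and $r_0\le r\le10$ are good for large $i$.

Neighbouring good pairs of comparable radii assign the same index $j$ to a point. This is clear in the book case. In the linear case with $k=2$, the index is the rank of $\theta$ among its $l$ clusters of values on the sheets above that point. For $k\ge3$ the coordinates are fixed and the two axes are $O(\eta)$-close. The two solutions are also $O(\eta)$-close in normalized units, since both are that close to the weighted mean of the sheets.

For $X\in M^i$, let $d(X)$ be the distance to $\Gamma^i\times\{0\}$, attained at $\xi$. If $(\xi,d(X))$ is good, then (a) shows that $X$ lies in the region of (b), so $X$ receives an index. This index is locally constant.

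{\bf Step 2: the first bad pair.} We claim that for large $i$ all pairs with $|\xi|\le3$ and $(|\xi|-1)_+^2<r\le10$ are good. Then the index is defined over all of $Q_{1/4}$. This contradicts Lemma~\ref{nosplit}(1) and finishes the proof.

If the claim fails, choose a bad pair $(\xi_*,r_*)$ for which $r-(|\xi|-1)_+^2$ exceeds half its supremum over the bad pairs. Then $r_*\to0$. Since $(|\xi|-1)_+^2\le2(|\xi_*|-1)_+^2+2|\xi-\xi_*|^2$, all pairs with
$$|\xi|\le3,\qquad 2r_*+2|\xi-\xi_*|^2\le r\le10$$
are good. Hence, for small fixed $s_0$, the index defines parts $M_1,\dots,M_l$ over
$$\mathcal R=\{16r_*^2\le s\le s_0,\ |z-\xi_*|\le3s^{1/3}\}.$$

Rescale about $(\xi_*,0)$ at scale $r_*$. In the book case we obtain a book or a multiple plane, by Lemma~\ref{nosplit}(2). In the linear case, Lemma~\ref{models}(1) with normalization $\eps_ir_*^{k-2}$ gives a model of degree at most $k$. It is nonzero because $(\xi_*,4r_*)$ is good, so it is a profile of degree $k$.

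In both cases each $M_j$ converges to a union of leaves of total multiplicity $m_j$. In the book case this follows from (\ref{moment}) below with $f=1$. Different $M_j$ give different leaves, again because $(\xi_*,4r_*)$ is good. By the maximality of $l$, each $M_j$ converges to exactly one leaf.

{\bf Step 3: the leaves have not changed.} Let $\chi$ be a standard cutoff of $|z-\xi_*|/s^{1/3}$, equal to $1$ on $[0,1]$ and supported in $[0,2]$.

{\em Case $k=2$.} Write $\rho=\rho_{\xi_*}$. By (B),
\begin{multline}\label{moment}
\Big|\frac d{dt}\int_{M_j}f\chi^2\rho-\int_{M_j}(\Box f)\chi^2\rho\Big|\\
\le C\sup|f|\Big(\int\chi^2|\varphi_{\xi_*}|^2\rho+e^{-cs^{-1/3}}\Big).
\end{multline}
By Dini's theorem on $\Gamma$, the time integral of the last bracket tends to zero as $i\to\infty$ and then $s_0\to0$. In the book case, taking $f=1$ and $f=\theta$ shows that the new book has the same multiplicities and angles as the old one.

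In the linear case take $f=q/\eps_i$, relative to the original $\phi_i$. It is bounded, and $|\Box f|\le o(1)\tau/\eps_i$ by (\ref{box}). By (\ref{cacc}) and (B), $\int_{\mathcal R}\tau^2\rho\le C\eps_i^2$. So $\int_{M_j}f\chi^2\rho$ has the same limit at both ends of the time interval. At $s=s_0$ this limit is $2m_ja_j$. At $s=16r_*^2$ it is $m_j(2a_j'+a_0)$, where the $a_j'$ are the new coefficients. The term $a_0$ comes from the change of comparison solution. This change alters $f$ by a bounded function of the base point, up to $o(1)$, so $a_0$ does not depend on $j$. Since $\sum m_ja_j=\sum m_ja_j'=0$, we get $a_j'=a_j$.

{\em Case $k\ge3$.} The solutions attached to the good pairs $(\xi_*,r)$ and $(\xi_*,2r)$ differ by at most $C\eps_ir^k$. Telescoping gives constant matrices $a_*\to I$ such that the solution at scale $r\ge2r_*$ has $|a-a_*|\le o(1)r^{1/2}$ on $Q_r(\xi_*)$.

Let $w$ be the fibre mean of $u$ on $M_j$ minus its fibre mean on $M^i$. It is unchanged if $u$ is replaced by $u-\phi$, for any $\phi$. So by (\ref{eq}) and Lemma~\ref{est}(1), the measure $w_t-{\rm tr}(a_*D^2w)$ has mass at most
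$$C\int_{Q_r(\xi_*)}(\tau^2+|a-a_*|\tau)\le o(1)\,\eps_i\,r^{k+5/2}$$
on the projection of $\mathcal R\cap Q_r(\xi_*)$.

Let $\rho_*$ be the backward heat kernel of $a_*$ centred at the projection of $(\xi_*,0)$, and take $\chi$ as a function on the base. Sum the last estimate over dyadic annuli and dyadic time intervals. It follows that the tensor $\int w\chi\,D^k\rho_*\,dx$ changes by at most $\eps_i(o(1)+Ce^{-cs_0^{-1/3}})$ between $s=s_0$ and $s=16r_*^2$. After division by $\eps_i$, its limits at the two ends are $(-1)^k$ times the $k$-th derivatives of the old and the new $j$-th polynomial. A homogeneous caloric polynomial is determined by these derivatives, so the leaves agree.

In all cases, Lemmas~\ref{nosplit} and \ref{profile} now show that $(\xi_*,r_*)$ satisfies (b)--(d) and the first half of (a) for large $i$. The continuum given by (a) for $(\xi_*,2r_*)$ converges to a segment containing $\mathcal A\cap B_{17}$, which gives the second half. So $(\xi_*,r_*)$ is good, a contradiction.
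\end{proof}

\begin{theorem}\label{disc}
The singular set $S$ of an admissible flow is compact and totally disconnected, and $\mathcal H^2(S)=0$.
\end{theorem}

\begin{proof}
Call $\xi$ {\em tame} for a local flow if, over some $Q_r(\xi)$, the flow is a finite disjoint union of collapsed parts, possibly none. This is an open condition. Call a nonempty compact set {\em large} if it is a continuum, or if all its nonempty relatively open subsets have positive $\mathcal H^2$-measure. Every neighbourhood of a point of a large set contains a large subset.

{\bf Step 1: every large set $\Gamma$ contains a tame point.} We prove this for all local flows, by induction on $m=\min_\Gamma\Theta$. The case $m=0$ follows from (A). By upper semicontinuity we may shrink $\Gamma$ so that $\Theta\equiv m$ on it.

Suppose that $M$ splits at a point of $\Gamma$. Both parts have density less than $m$ nearby. By induction, some large subset of $\Gamma$ is tame for the first part, and it contains a point that is tame for the second. If $M$ is flat at a point of $\Gamma$, we use Proposition~\ref{suc}. For a continuum there is no other possibility, by Proposition~\ref{sep}.

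It remains to exclude a set $\Gamma$ of positive measure with no splitting and no flat point. Let $\mu_0$ be the limit of the area measures as $t\to0$. By (A), $\mu_0(\Gamma)>0$. At a point where $\Gamma$ has $\mu_0$-density one, the rescalings of $\Gamma$ fill every tangent cone. By Lemma~\ref{nosplit}(2) these cones are multiple planes. Lemma~\ref{models} then gives a nonzero model with $N_x\equiv k$ for all $x\in\R^2$. It has $p=0$, so it is a nonzero profile of degree $0$. This is impossible.

Hence the closed set $B$ of points that are not tame is totally disconnected and $\mathcal H^2$-null. It lies in $\{\Theta\ge2\}$, which is compact by (\ref{ends}).

{\bf Step 2: continuation of sheets.} Let $N_1,N_2$ be the surfaces of two disjoint collapsed parts over the same cylinder. We claim that the open subset of $N_1$ where their germs agree is closed. Otherwise it has a boundary point $\xi$ that lies on the boundary of a disc contained in it. By flatness, the potential of each part agrees to infinite order at $(\xi,0)$ with a formal power series solution. After adding a constant to one potential, the two series agree at $t=0$, because the surfaces agree on the disc. The equation then makes them equal. So the union of the two parts is flat at $\xi$. By Proposition~\ref{suc} the germs agree at $\xi$, a contradiction.

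The germs of these surfaces therefore form a surface properly immersed in $\C^2\setminus B$. The total multiplicity of a germ is locally constant on it.

{\bf Step 3: multiplicity one.} Let $N$ be the union of the components of multiplicity at least two. Its image lies in $\{\Theta\ge2\}$, so it is bounded and $N$ has finite area.

Let $\Pi:\C^2\to\R^2$ be linear, and let $\zeta\notin\Pi(B)$ be a regular value of $\Pi|_N$. Cover $B$ by finitely many disjoint open sets, each mapped by $\Pi$ into a disc that misses $\zeta$. Choose a compact subsurface of $N$ whose interior contains all points outside these sets. Each of its boundary curves lies in one of the sets, and so has winding number zero about $\zeta$. Thus $\Pi|_N$ has degree zero at $\zeta$. Since $\Pi(B)$ is null, $\int_N\Pi^*(d\zeta_1\wedge d\zeta_2)=0$.

The form $\Omega_0$ is a sum of such pullbacks and is positive on $N$. Hence $N$ is empty. All collapsed parts thus have density one, and $S\subset B$ by (B).
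\end{proof}

\section{Isolated singularities}

We first need a substitute for Lelong's monotonicity of area ratios on a single slice.

\begin{lemma}\label{static}
Let $\Sigma$ be a Lagrangian surface properly immersed in $B_R$, with $|\theta-\theta_0|\le1/3$ and area less than $\frac43\pi R^2$. Then ${\rm Area}(\Sigma\cap B_r)\le\frac32\pi r^2$ for all $r\le R$.
\end{lemma}

\begin{proof}
Let $a(r)=\int_{\Sigma\cap B_r}\Omega_0$. Suppose that $r$ is a regular radius with $a(r)/r^2\in(\pi,2\pi)$. Scale so that $r=1$, and let $\gamma=\Sigma\cap\partial B_1$.

The form $\Omega_0$ is the K\"ahler form of an orthogonal complex structure. Its Hopf map is a Riemannian submersion of $\partial B_1$ onto a sphere of area $\pi$. By Stokes' theorem, the vertical component of $\gamma'$ has integral $2a$, and the projection of $\gamma$ encloses algebraic area $a$ modulo $\pi$. Apply the spherical isoperimetric inequality to the superlevel sets of the winding number, and use that $\sqrt{A(\pi-A)}$ is subadditive on $\R/\pi\mathbb Z$. The projection thus has squared length at least $4(a-\pi)(2\pi-a)$. Therefore
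$${\rm Length}(\gamma)^2\ge(2a)^2+4(a-\pi)(2\pi-a).$$
At $a=4\pi/3$ the right side equals $\frac98(2a)^2$. By the coarea formula $a'\ge\cos(1/3)\,{\rm Length}(\gamma)$, and $\cos^2(1/3)>8/9$.

So $(a/r^2)'>0$ at almost every radius where $a/r^2$ is close to $4\pi/3$. Since $a$ is nondecreasing, $a/r^2$ cannot cross $4\pi/3$ downwards as $r$ increases. Hence $a(r)\le\frac43\pi r^2$ for all $r\le R$, and the area is at most $a(r)/\cos(1/3)\le\frac32\pi r^2$.
\end{proof}

\begin{theorem}\label{main}
Let $\xi_0$ be a non isolated singular point of an admissible flow. Then some tangent flow at $(\xi_0,0)$ has a line that is contained in at least three of its planes, counted with multiplicity, and two of these planes have Lagrangian angles that differ by more than $\pi/5$.
\end{theorem}

\begin{proof}
Take $\xi_0=0$ and singular points $\xi_k\ne0$ such that $r_k=|\xi_k|$ satisfies $r_{k+1}\le r_k/8$. We may assume that $\xi_k/r_k\to e$ and that the rescalings at scale $r_k$ converge to a cone $\mathcal C$. Let $\mathcal C_e$ be the sum of the planes of $\mathcal C$ through $e$. Suppose that $\mathcal C_e$ has at most two planes counted with multiplicity, or that its angles lie in an interval of length $\pi/5$. We show that some $\xi_k$ is not singular.

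{\bf Step 1: two monotone integers.} Let $b_t(r)$ be the rank of the map $H_1(M_t\cap B_r;\mathbb Z_2)\to H_1(L;\mathbb Z_2)$. It is bounded and nondecreasing in $r$. Let $n_t(r)$ be the number of components of $M_t\cap B_r$ that meet $B_{r/2}$. It is bounded by (A). If $r$ is small and $r\ge\sqrt s$, each such component also meets $B_{r/4}$, because nonzero subcycles in Lemma~\ref{cone} are cones. So $n_t(r)\le n_t(r')$ whenever $\sqrt s\le r'\le r/2$.

We also note that compact components of $M_t\setminus B_{2r}$ have area at most $Cr^2$. To see this, integrate $\Omega_0$ against a cutoff that vanishes on $B_{2r}$ and equals $1$ outside $B_{3r}$, and use Stokes' theorem. By (A), these components lie in $B_{(A-1)r}$ for a fixed $A$.

{\bf Step 2: counting branched sheets.} Choose $\kappa<1/8$ such that $\mathcal C=\mathcal C_e$ within $2\kappa$ of the segment $[\frac18,A]e$. The linear map
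$$\Pi=(\pi_1,\pi_2)=(\langle e,\cdot\rangle,\Omega_0(e,\cdot))$$
is an orientation preserving isomorphism on each plane of $\mathcal C_e$.

For $s\le r_k^2/4$, let $\Sigma=M_t/r_k$. Call $k$ {\em exceptional at time $t$} if some component $D$ of $\Sigma\cap B_\kappa(e)$ has area at least $\frac54\pi\kappa^2$. We claim that for large $k$ this implies
\begin{equation}\label{jump}
b_t(2r_k)>b_t(r_k/2)\qquad\text{or}\qquad n_t(2r_k)<n_t(r_k/2).
\end{equation}

Consider any sequence of exceptional pairs $(k,t)$ with $k\to\infty$. Then $D$ subconverges to a subcycle of $\mathcal C_e$, made of $d$ half-discs on each side of $\{\pi_2=0\}$. By the area bound $d\ge2$, and $\Pi|_D$ has degree $d$ near $\Pi(e)$.

By Lemma~\ref{cone}, the integral of the negative part of the Jacobian of $\Pi|_\Sigma$ tends to zero near the segment. By the coarea formula there are regular values $c\to0$ such that the negative variation of $\pi_1$ along the oriented curve $\{\pi_2=c,\ \frac18\le\pi_1\le A\}$ tends to zero there. This curve converges to the segment. It consists of {\em long arcs}, all running from $\pi_1=\frac18$ to $\pi_1=A$, and of loops and short end arcs on which $\pi_1$ has oscillation $o(1)$. Loops contribute nothing to the degree, and each long arc contributes one to a single component of $\Sigma\cap B_\kappa(e)$. So $D$ meets at least two long arcs.

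Choose an embedded path $\gamma\subset D$, transverse to $\{\pi_2=c\}$, that joins two different long arcs and has interior disjoint from all long arcs. If the inner ends of these two arcs lie in different components of $\Sigma\cap B_{1/2}$, the second alternative of (\ref{jump}) holds.

Otherwise join the inner ends in $\Sigma\cap B_{1/2}$. Together with $\gamma$ and the inner portions of the arcs, this gives a closed curve $c_1\subset\Sigma\cap B_2$. By Step 1, the outer ends can be joined to infinity outside $B_2$. Together with $\gamma$ and the outer portions, this gives a proper curve $c_2$ that avoids $B_{1/2}$.

If $\gamma$ crosses some loop an odd number of times, then $c_1$ has odd intersection with that loop. If not, $\gamma$ attaches to both long arcs on the same side of $\{\pi_2=c\}$. The inner and outer portions then alternate around $\gamma$, so $c_1$ has odd intersection with $c_2$. In both cases $c_1$ has odd intersection with a locally finite cycle that avoids $B_{1/2}$. Hence it is not homologous to a cycle of $\Sigma\cap B_{1/2}$, which is the first alternative of (\ref{jump}).

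By (\ref{jump}) and Step 1, the number of indices that are exceptional at any one time is bounded. So, after discarding finitely many indices, each $k$ is non exceptional at a sequence of times $t\to0$.

{\bf Step 3: area ratios.} Let $k$ be large and non exceptional at time $t$. We claim that each component $D$ of $\Sigma\cap B_\kappa(e)$ satisfies
\begin{equation}\label{ratio}
{\rm Area}\big(D\cap B_r(\xi_k/r_k)\big)\le\tfrac32\pi r^2\quad\text{for }r=2^{-j}\kappa\ge\sqrt s/r_k,\ j\ge1.
\end{equation}
If the angles of $\mathcal C_e$ lie in an interval of length $\pi/5<2/3$, then (C) gives $|\theta-\theta_0|\le1/3$ on $D$ for some $\theta_0$, and Lemma~\ref{static} applies.

Suppose instead that $\mathcal C_e$ has at most two planes and that (\ref{ratio}) fails along a sequence $k\to\infty$. Let $r$ be the largest radius at which it fails. Since $D$ subconverges to at most two half-discs, $r\to0$. Since $\Theta(\xi_k)\ge2$ and $\mathcal C$ has density at most two at $e$, the rescalings about $\xi_k$ at scale $rr_k$ are conical, and their cone consists of two planes. Every subcycle of such a cone has integer density. So the area ratios of $D$ at the radii $r$ and $2r$ tend to the same integer. But the first exceeds $3/2$ and the second does not. This contradiction proves (\ref{ratio}).

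{\bf Step 4: regularity.} Fix a large $k$. By Theorem~\ref{disc}, $\xi_k$ has a smoothly bounded neighbourhood $U\subset B_{\kappa r_k/2}(\xi_k)$ with $\partial U\cap S=\emptyset$. Near $\partial U$ the flow extends smoothly to $t=0$, and by Sard's theorem we may assume that the limit is transverse to $\partial U$.

Hence $M$ is a product over $\bar U\times(t_1,0)$ for some $t_1<0$. So over $U\times(t_1,0)$ it has finitely many components, each with connected slices. At non exceptional times each such slice lies in a single $r_kD$. Letting $t\to0$ in (\ref{ratio}) and using Lemma~\ref{cone}, we see that each component has density at most $3/2$ at $\xi_k$, and therefore at most one. By (B), $\xi_k$ is not singular, a contradiction.
\end{proof}

\begin{corollary}\label{special}
A singular point of an admissible flow is isolated if it has density two, or if one of its tangent flows is special Lagrangian, with any multiplicities.
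\end{corollary}

\begin{proof}
The total multiplicity of a tangent flow is $\Theta$. By \cite[Theorem A]{N}, its set of Lagrangian angles does not depend on the tangent flow chosen. Now apply Theorem~\ref{main}.
\end{proof}

\begin{corollary}\label{finite}
Suppose that the initial surface of an admissible flow has $\osc\theta\le\pi/5$, or that its entropy (the supremum of its Gaussian area ratios) is less than three. Then the flow converges smoothly as $t\to0$ outside a finite set of points.
\end{corollary}

\begin{proof}
The oscillation of $\theta$ does not increase along the flow, and $\Theta$ is at most the initial entropy. So $S$ is discrete by Theorem~\ref{main}, and it is compact by Theorem~\ref{disc}.
\end{proof}

\begin{thebibliography}{LSS2}

\bibitem[Al]{Al} F.~J.~Almgren, {\em Almgren's big regularity paper}, World Scientific, 2000.

\bibitem[BD]{BD} C.~Brena and S.~Decio, {\em Unique continuation for area minimizing currents}, arXiv:2406.07600.

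\bibitem[BN]{BN} R.~Buzano and H.~T.~Nguyen, {\em Singularities in mean curvature flow of immersed surfaces}, arXiv:2612.28756.

\bibitem[CL]{CL} I.~Castro and A.~M.~Lerma, {\em Translating solitons for Lagrangian mean curvature flow in complex Euclidean plane}, arXiv:1007.1886.

\bibitem[Ch]{Ch} S.~X.-D.~Chang, {\em Two dimensional area minimizing integral currents are classical minimal surfaces}, J. Amer. Math. Soc. {\bf 1} (1988).

\bibitem[ChL]{ChL} J.~Chen and J.~Li, {\em Singularity of mean curvature flow of Lagrangian submanifolds}, Invent. Math. {\bf 156} (2004).

\bibitem[DS]{DS} C.~De Lellis and E.~Spadaro, {\em Regularity of area minimizing currents II: center manifold}, Ann. of Math. {\bf 183} (2016).

\bibitem[E]{E} K.~Ecker, {\em Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem[EF]{EF} L.~Escauriaza and F.~J.~Fern\'andez, {\em Unique continuation for parabolic operators}, Ark. Mat. {\bf 41} (2003).

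\bibitem[HS]{HS} A.~Halavati and L.~Spolaor, {\em Carleman estimates for stationary $Q$-valued maps: a variational approach}, arXiv:2508.14388.

\bibitem[Hu]{Hu} G.~Huisken, {\em Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. {\bf 31} (1990).

\bibitem[I]{I} T.~Ilmanen, {\em Singularities of mean curvature flow of surfaces}, arXiv:2601.21133.

\bibitem[JLT]{JLT} D.~Joyce, Y.-I.~Lee and M.-P.~Tsui, {\em Self-similar solutions and translating solitons for Lagrangian mean curvature flow}, J. Differential Geom. {\bf 84} (2010).

\bibitem[LS]{LS} Y.~Li and G.~Sz\'ekelyhidi, {\em Singularity formations in Lagrangian mean curvature flow}, arXiv:2410.22172.

\bibitem[LSS1]{LSS1} J.~D.~Lotay, F.~Schulze and G.~Sz\'ekelyhidi, {\em Ancient solutions and translators of Lagrangian mean curvature flow}, arXiv:2204.13836.

\bibitem[LSS2]{LSS2} J.~D.~Lotay, F.~Schulze and G.~Sz\'ekelyhidi, {\em Neck pinches along the Lagrangian mean curvature flow of surfaces}, arXiv:2208.11054.

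\bibitem[N]{N} A.~Neves, {\em Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. {\bf 168} (2007).

\bibitem[NT]{NT} A.~Neves and G.~Tian, {\em Translating solutions to Lagrangian mean curvature flow}, Trans. Amer. Math. Soc. {\bf 365} (2013).

\bibitem[P]{P} C.-C.~Poon, {\em Unique continuation for parabolic equations}, Comm. Partial Differential Equations {\bf 21} (1996).

\bibitem[RT]{RT} T.~Rivi\`ere and G.~Tian, {\em The singular set of 1-1 integral currents}, Ann. of Math. {\bf 169} (2009).

\bibitem[Sz]{Sz} G.~Sz\'ekelyhidi, {\em Generic neck pinch singularities along 2D Lagrangian mean curvature flow}, arXiv:2602.15771.

\bibitem[Wa]{Wa} M.-T.~Wang, {\em Mean curvature flow of surfaces in Einstein four-manifolds}, J. Differential Geom. {\bf 57} (2001).

\bibitem[Wh]{Wh} B.~White, {\em A local regularity theorem for mean curvature flow}, Ann. of Math. {\bf 161} (2005).

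\end{thebibliography}

\end{document}
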